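\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathbb{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title[Grace's Theorem and Complex Zero Decreasing Operators]{Grace's Theorem
in Higher Codimension and the Classification of Complex Zero Decreasing
Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize all linear operators $T$ on real polynomials for which $T[F]$
never has more non-real zeros than $F$. The criterion is that certain
determinants, formed from the symbol of $T$, do not vanish in the upper
half-plane. The first determinant corresponds to the theorem of Borcea and
Br\"and\'en on operators preserving real zeros. For diagonal operators we obtain
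an algebraic and a transcendental characterization of all complex zero
decreasing sequences. This answers the Karlin--Laguerre problem without any
growth restriction. The main tool is an extension of Grace's theorem from
pencils of real polynomials to spaces of any even dimension, which we derive
from corresponding extensions of the theorems of Rolle and Laguerre.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{bccg} Bakan, Craven, Csordas, and Golub write: ``The following problem,
suggested by Laguerre's Theorem (1884), remains open: Characterize all real
sequences $\{\mu_k\}_{k=0}^\infty$ which have the zero-diminishing property''.
The property in question is that $\sum\mu_ka_kz^k$ never has more real zeros
than the real polynomial $\sum a_kz^k$.

Let $Z(F)$ be the number of non-real zeros of $F$, counted with multiplicity,
and set $Z(0):=0$. The theorem they refer to is the following.

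\begin{theorem}[Laguerre; see \cite{cc04}]\label{thm:laguerre}
Let $\varphi$ be a locally uniform limit of real polynomials with only real
zeros, and suppose $\varphi$ has no zero in $[0,\infty)$. Then, for all real
$a_0,\ldots,a_n$,
\[
Z\Big(\sum_{j=0}^n\varphi(j)a_jz^j\Big)\leq Z\Big(\sum_{j=0}^na_jz^j\Big).
\]
\end{theorem}

A linear operator $T$ on $\R[z]$, or on the space $\R_n[z]$ of real polynomials
of degree $\leq n$, is called \emph{complex zero decreasing} if
$Z(T[F])\leq Z(F)$ for all $F$. A real sequence $\{\lambda_j\}_{j=0}^\infty$ is
called complex zero decreasing if the operator $z^j\mapsto\lambda_jz^j$ is. When
no $\lambda_j$ vanishes, this means that $\{1/\lambda_j\}$ is zero-diminishing.
The characterization of these sequences is known as the Karlin--Laguerre problem
\cite[p.~382]{karlin}. The same question for arbitrary linear operators is one
of the open problems in the survey \cite{cc04} of Craven and Csordas.

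In this paper we answer both questions. The answers have the same form as those
of P\'olya and Schur \cite{ps} and of Borcea and Br\"and\'en \cite{bb} for
polynomials with only real zeros: they are conditions on a generating function
of the operator.

\subsection{Earlier partial solutions}

Craven and Csordas \cite{cc95} determined the complex zero decreasing sequences
that are interpolated by polynomials. Sequences that do not decay faster than
geometrically were treated in \cite{bccg}, and certain sequences interpolated by
functions of exponential type in \cite{bcc}. The strongest result in this
direction is due to Bakan and Ruscheweyh \cite{br}. They showed that the
zero-diminishing sequences which satisfy a Carleman condition are of the kind
given by Theorem \ref{thm:laguerre}. A tropical approach to rapidly decreasing
sequences was proposed in \cite{fns}. The classification is still described as
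open in \cite{lawless}.

Less is known about operators that are not diagonal. Operators which leave the
leading term of every polynomial unchanged are studied in \cite{cpp}, and
families of examples related to orthogonal polynomials are constructed in
\cite{bunton}.

\subsection{Operators preserving real zeros}

Let $\U$ be the open upper half-plane. If the inequality $Z(T[F])\leq Z(F)$ is
required only when $Z(F)=0$, then a complete answer is known.

\begin{theorem}[Borcea, Br\"and\'en \cite{bb}]\label{thm:bb}
A linear operator $T:\R_n[z]\to\R[z]$ satisfies $Z(T[F])=0$ whenever $Z(F)=0$
if, and only if, either $Z(T[F])=0$ for all $F\in\R_n[z]$, or one of the
polynomials $T[(z+w)^n]$ and $T[(z-w)^n]$ has no zero in $\U\times\U$.
\end{theorem}

This rests on Grace's theorem \cite{grace}, which controls one complex linear
condition on $F$, such as $T[F](z_1)=0$. To count non-real zeros one has to
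control $k$ such conditions at the same time.

We do this by adapting the induction with which Lamprecht \cite{lam} proved his
$q$-extension of the Grace--Szeg\"o convolution theorem. He works with pairs of
polynomials whose zeros are interspersed, and he removes the real zeros $t$ of
$F$ one at a time. Passing from $F$ to $F/(z-t)$ amounts to taking a polar
derivative (in his setting, a $q$-analogue of one) of the other factor of the
convolution. Suitable extensions of the theorems of Rolle and Laguerre then allow
an induction on the degree.

We follow this plan with pairs replaced by spaces of dimension $2k$. Two
independent real polynomials have interspersed zeros exactly when no non-trivial
real combination of them has a non-real zero \cite[Sec.~6.3]{rs}. In dimension
$2k$ the right condition turns out to be that no non-trivial combination has a
non-real zero \emph{of order at least $k$}. The main work is to prove Rolle's
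theorem for this condition.

\section{Main results}

\subsection{The classification of complex zero decreasing operators}

Let $T:\R_n[z]\to\R[z]$ be linear. We extend $T$ to complex coefficients and set
\[
G(z,w):=T[(1+zw)^n],\qquad G_j:=\frac{\partial^jG}{\partial w^j},\qquad
\kappa(T):=\frac12\max_{F\in\R_n[z]}Z(T[F]).
\]
For $k\in\N$ and $z_1,\ldots,z_k,w\in\U$ we write
$(\zeta_1,\ldots,\zeta_{2k}):=(z_1,\bar z_1,\ldots,z_k,\bar z_k)$ and define
$D_k=D_k(z_1,\ldots,z_k;w)$ by
\begin{equation}\label{eq:D}
D_k:=\frac{\det\big(G_0(\zeta_i,w),\ldots,G_{k-1}(\zeta_i,w),
G_0(\zeta_i,\bar w),\ldots,G_{k-1}(\zeta_i,\bar w)\big)_{i=1}^{2k}}
{\prod_{i<l}(\zeta_l-\zeta_i)}.
\end{equation}
The quotient is a polynomial in the $\zeta_i$, $w$, and $\bar w$, so it is also
defined when some of the $z_i$ coincide. For $2k\leq n+1$ we further set
\[
V_k(w):=\big\{\Re\big[(1+zw)^{n-k+1}g(z)\big]:\ g\in\C[z],\ \deg g<k\big\}
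\subset\R_n[z],
\]
where $\Re$ is applied to the coefficients. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $T:\R_n[z]\to\R[z]$ be linear, let $d\in\N\cup\{\infty\}$, and set
$e:=\min\{d,\kappa(T)\}$. The following are equivalent.
\begin{enumerate}
\item[(a)] $Z(T[F])\leq Z(F)$ for all $F\in\R_n[z]$ with $Z(F)<2d$.
\item[(b)] For $k=1,\ldots,e$ the function $D_k$ has no zero in $\U^{k+1}$.
\item[(c)] We have $2e\leq n$, and for $k=1,\ldots,e$ and $w\in\U$ the operator
$T$ maps every non-zero element of $V_k(w)$ to a non-zero polynomial with at
most $2k-2$ non-real zeros.
\end{enumerate}
In particular, $T$ is complex zero decreasing if, and only if, none of
$D_1,\ldots,D_{\kappa(T)}$ vanishes when all its arguments lie in $\U$.
\end{theorem}

An operator on $\R[z]$ is complex zero decreasing when all its restrictions to
the spaces $\R_n[z]$ are. Theorem \ref{thm:main} therefore classifies these
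operators as well.

The number of variables in the $k$th condition does not depend on $n$. For $k=1$
we have
\[
D_1(z;w)=\frac{|G(z,w)|^2-|G(z,\bar w)|^2}{\bar z-z},
\]
so the case $d=1$ is a Hermite--Biehler form of Theorem \ref{thm:bb}. The first
alternative in that theorem is the case $\kappa(T)=0$. The next result shows
that the conditions in (b) do not follow from one another.

\begin{theorem}\label{thm:indep}
Let $1\leq k<n/2$. There is an invertible linear operator on $\R_n[z]$ which is
not complex zero decreasing, although $D_j$ has no zero in $\U^{j+1}$ for every
$j\leq n/2$ with $j\neq k$.
\end{theorem}

\subsection{Grace's theorem in higher codimension}

For $F=\sum\binom nja_jz^j$ and $u=\sum\binom njb_jz^j$ of degree $\leq n$, the
Grace--Szeg\"o convolution and the associated symmetric bilinear form are
\[
F*_nu:=\sum_{j=0}^n\binom nja_jb_jz^j,\qquad
\langle F,u\rangle_n:=(F*_nu)(1).
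\]
Up to the substitution $z\mapsto-1/z$ in one argument, this is the classical
apolarity form. We write $U^\perp$ for the orthogonal complement in $\R_n[z]$ of
a subspace $U\subset\R_n[z]$.

As in \cite{lam}, a polynomial $F\in\R_n[z]\setminus\{0\}$ is considered to have
a zero of order $n-\deg F$ at $\infty$. We denote by $S_n(F)$ the number of
points of $\overline\R:=\R\cup\{\infty\}$ at which $F$ has a zero of odd order.

Let $U\subset\R_n[z]$ be a subspace of dimension $2k$. We call $U$
\emph{unisolvent} if no $u\in U\setminus\{0\}$ has a non-real zero of order
$\geq k$. We call $U$ a \emph{Grace space} if
\[
S_n(F)\leq n-2k\quad\mbox{for all}\quad F\in U^\perp\setminus\{0\}.
\]
In the language of approximation theory, this says that $U^\perp$ is a weak
Chebyshev space on $\overline\R$. The space $\{0\}$ has both properties.

\begin{theorem}\label{thm:grace}
Let $U_1\subset\cdots\subset U_k\subset\R_n[z]$ be subspaces with
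$\dim U_j=2j$. Then all $U_j$ are Grace spaces if, and only if, all $U_j$ are
unisolvent.
\end{theorem}

For $k=1$ this is a real form of Grace's theorem for a half-plane.

\subsection{Injective operators}

For injective operators the complex parameter $w$ can be replaced by a real one.
It is then enough to test polynomials with one real zero of high order.

\begin{theorem}\label{thm:inj}
An injective linear operator $T:\R_n[z]\to\R[z]$ is complex zero decreasing if,
and only if,
\begin{equation}\label{eq:test}
Z\big(T[(z-y)^rg]\big)\leq\deg g
\end{equation}
for all $y\in\R$, $r\in\N_0$, and $g\in\R[z]\setminus\{0\}$ with
$r+\deg g\leq n$.
\end{theorem}

An example in Section \ref{sec:seq} shows that this fails without injectivity.

\subsection{The Karlin--Laguerre problem}

Let $\theta:=z\,d/dz$. Every diagonal operator on $\R_n[z]$ has the form
$F\mapsto F*_nH$. For these operators, injective or not, the criterion involves
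$H$ alone.

\begin{theorem}\label{thm:finite}
Let $H\in\R_n[z]$. We have $Z(F*_nH)\leq Z(F)$ for all $F\in\R_n[z]$ if, and
only if, $Z(P(\theta)H)\leq\deg P$ for all $P\in\R[z]\setminus\{0\}$.
\end{theorem}

\begin{theorem}\label{thm:karlin}
Let $\{\lambda_j\}_{j=0}^\infty$ be a real sequence and set
\[
J_n(z):=\sum_{j=0}^n\binom nj\lambda_jz^j,\qquad
\Psi(z):=\sum_{j=0}^\infty\frac{\lambda_j}{j!}z^j.
\]
The following are equivalent.
\begin{enumerate}
\item[(a)] $\{\lambda_j\}$ is complex zero decreasing.
\item[(b)] $Z(P(\theta)J_n)\leq\deg P$ for all $n\in\N$ and
$P\in\R[z]\setminus\{0\}$.
\item[(c)] $\Psi$ is an entire function of exponential type, and
$Z(P(\theta)\Psi)\leq\deg P$ for all $P\in\R[z]\setminus\{0\}$.
\end{enumerate}
\end{theorem}

If only polynomials $P$ of degree $\leq1$ are admitted, then (b) and (c) become
the algebraic and the transcendental characterization of multiplier sequences in
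\cite{ps}. Since $\theta J_n=n(J_n-J_{n-1})$, condition (b) says that every real
combination of $J_{n-d},\ldots,J_n$ has at most $d$ non-real zeros. Thus a
sequence is complex zero decreasing exactly when its Jensen polynomials have the
oscillation property familiar from orthogonal polynomials.

If $\Psi$ is not a polynomial, the inequalities in (c) say that the functions
\[
\det\big(\Psi(\zeta_i),\theta\Psi(\zeta_i),\ldots,
\theta^{2k-1}\Psi(\zeta_i)\big)_{i=1}^{2k}\Big/\prod_{i<l}(\zeta_l-\zeta_i),
\qquad k\in\N,
\]
do not vanish for $z_1,\ldots,z_k\in\U$. Unlike the results of \cite{bccg,br},
Theorem \ref{thm:karlin} applies to all real sequences. It does not provide a
product formula for them.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects elementary facts on sign changes and
apolarity, and Section \ref{sec:spaces} contains the basic properties of Grace
spaces. The extensions of the theorems of Rolle and Laguerre (Theorems
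\ref{thm:rolle} and \ref{thm:polar}) are proved in Section \ref{sec:rolle}.
Theorems \ref{thm:main}, \ref{thm:indep}, and \ref{thm:grace} follow in Section
\ref{sec:proofs}. The last section is independent of these and contains the
proofs of Theorems \ref{thm:inj}, \ref{thm:finite}, and \ref{thm:karlin}.

\section{Sign Changes, Apolarity, and Dilations}\label{sec:prelim}

For $F\in\R_n[z]\setminus\{0\}$ we have
\begin{equation}\label{eq:SZ}
S_n(F)\equiv n\pmod 2\qquad\mbox{and}\qquad Z(F)\leq n-S_n(F),
\end{equation}
with equality if all zeros of $F$ in $\overline\R$ are simple. Both $Z$ and $S_n$
are lower semicontinuous on $\R_n[z]\setminus\{0\}$. For $Z$ this is Hurwitz's
theorem. For $S_n$ it holds because $S_n(F)$ counts the sign changes of
$\phi\mapsto F(\tan\phi)\cos^n\phi$ modulo $\pi$.

The form $\langle\cdot,\cdot\rangle_n$ satisfies
\begin{equation}\label{eq:repr}
\langle(1+zw)^n,u\rangle_n=u(w),\qquad w\in\C.
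\end{equation}
For an invertible real matrix
$A=\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)$ we set
\[
A_n[u](z):=(cz+d)^n\,u\Big(\frac{az+b}{cz+d}\Big),\qquad u\in\R_n[z].
\]
This substitution preserves $S_n$, $Z$, and unisolvence. Moreover,
\begin{equation}\label{eq:adj}
\langle F,A_n[u]\rangle_n=\langle(A^{\top})_n[F],u\rangle_n.
\end{equation}
Indeed, for $F=(1+zw)^n$ this follows from \eqref{eq:repr}, and these
polynomials span $\R_n[z]$ as $w$ runs through $\R$.

For $u\in\R_n[z]$ and $t\in\R$ we define the following elements of
$\R_{n-1}[z]$:
\[
\Delta_nu:=\frac{u'}n,\qquad\Delta_n^*u:=u-\frac{zu'}n,\qquad
\nabla_tu:=\Delta_nu-t\Delta_n^*u.
\]
The first two are the case $q=1$ of the operators in \cite{lam}, and $\nabla_t$
is a multiple of the polar derivative with respect to $-1/t$. If
$u=\sum\binom njb_jz^j$, then
\begin{equation}\label{eq:shift}
\Delta_nu=\sum_{j=0}^{n-1}\binom{n-1}jb_{j+1}z^j,\qquad
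\Delta_n^*u=\sum_{j=0}^{n-1}\binom{n-1}jb_jz^j.
\end{equation}
Hence $\langle(z-t)K,u\rangle_n=\langle K,\nabla_tu\rangle_{n-1}$ for
$K\in\R_{n-1}[z]$. Writing $F_t:=F/(z-t)$, we obtain for every subspace
$U\subset\R_n[z]$
\begin{equation}\label{eq:perp}
(\nabla_tU)^\perp=\{F_t:\ F\in U^\perp,\ F(t)=0\},
\end{equation}
where the complement on the left is taken in $\R_{n-1}[z]$.

Limits of subspaces are always taken in the Grassmannian.

\begin{lemma}\label{lem:dil}
Let $Y\subset\R_n[z]$ be a subspace of dimension $N$, and set
$Y_\rho:=\{u(\rho z):u\in Y\}$ for $\rho>0$. As $\rho\to0$ and $\rho\to\infty$,
the spaces $Y_\rho$ converge to spaces $Y_0$ and $Y_\infty$, each spanned by $N$
monomials. The exponents for $Y_\infty$ are the degrees of the non-zero elements
of $Y$. No non-zero element of $Y_0$ or $Y_\infty$ has a zero of order $\geq N$
in $\C\setminus\{0\}$.
\end{lemma}

\begin{proof}
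Choose a basis of $Y$ whose members have distinct orders at $0$, or distinct
degrees. After normalization their dilates tend to distinct monomials. If
$\sum_{i=1}^Nc_iz^{e_i}$ has a zero of order $\geq N$ at $\omega\neq0$, then
$\sum_ic_i\omega^{e_i}e_i^j=0$ for $0\leq j<N$. By Vandermonde's determinant all
$c_i$ vanish.
\end{proof}

\section{Grace Spaces and Unisolvent Spaces}\label{sec:spaces}

The second part of the next lemma is a form of the Sturm--Hurwitz theorem on
sign changes of trigonometric sums \cite{hurwitz}.

\begin{lemma}\label{lem:sh}
Let $k\in\N$, $2k\leq n+1$, and $w\in\U$.
\begin{enumerate}
\item[(a)] $V_k(w)$ has dimension $2k$. The polynomials
$\partial_w^j(1+zw)^n$, $0\leq j<k$, together with those obtained by conjugating
their coefficients, form a basis of its complexification. The space
$V_k(w)^\perp$ consists of those $u\in\R_n[z]$ that vanish to order $\geq k$ at
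$w$.
\item[(b)] Every $F\in V_k(w)\setminus\{0\}$ satisfies $S_n(F)\geq n-2k+2$, and
hence $Z(F)\leq2k-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $\partial_w^j(1+zw)^n$ is a non-zero multiple of
$z^j(1+zw)^{n-j}$. For $0\leq j<k$ these polynomials span the space of all
$(1+zw)^{n-k+1}g$ with $\deg g<k$. By \eqref{eq:repr}, they and their conjugates
represent the functionals $u\mapsto u^{(j)}(w)$ and $u\mapsto u^{(j)}(\bar w)$.
These are independent because $2k\leq n+1$. This proves (a).

Let $F=\Re[(1+zw)^{n-k+1}g]\neq0$ and suppose (b) fails. By \eqref{eq:SZ} we
then have $S_n(F)\leq n-2k$. So there is a real polynomial $p\neq0$ of degree
$\leq n-2k$ with $pF\geq0$ on $\R$, and
\[
0<\int_\R\frac{p(x)F(x)}{|1+xw|^{2(n-k+1)}}\,dx
=\Re\int_\R\frac{p(x)g(x)}{(1+x\bar w)^{n-k+1}}\,dx.
\]
The last integrand is $O(x^{-2})$ at infinity and has no pole in one of the two
closed half-planes. Its integral is therefore $0$, a contradiction.
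\end{proof}

\begin{lemma}\label{lem:basic}
Let $U\subset\R_n[z]$ have dimension $2k$ with $k\in\N$.
\begin{enumerate}
\item[(a)] $U$ is unisolvent if, and only if, $U^\perp\cap V_k(w)=\{0\}$ for all
$w\in\U$.
\item[(b)] If $U$ is a Grace space, then $U$ is unisolvent, and every $A_n[U]$ is
a Grace space.
\item[(c)] If $U$ is a limit of Grace spaces, then $U$ is a Grace space.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sh}(a), $U$ is unisolvent exactly when
$U\cap V_k(w)^\perp=\{0\}$ for all $w\in\U$. Since $U$ and $V_k(w)$ have the
same dimension, this gives (a). Statement (b) follows from (a), Lemma
\ref{lem:sh}(b), and \eqref{eq:adj}. Statement (c) follows from the lower
semicontinuity of $S_n$.
\end{proof}

The next lemma allows us to remove one real zero at a time.

\begin{lemma}\label{lem:remove}
Let $U\subset\R_n[z]$ have dimension $2k$, where $k\in\N_0$ and $n\geq2k+1$.
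Then $U$ is a Grace space if, and only if, $\nabla_tU$ is a Grace space of
dimension $2k$ in $\R_{n-1}[z]$ for all but finitely many $t\in\R$.
\end{lemma}

\begin{proof}
The space $W:=U^\perp$ has dimension $n+1-2k\geq2$.

Suppose $U$ is a Grace space. Take independent $F,K\in W$ and let $t\in\R$ not be
a zero of $F'K-FK'$. Then $F$ and $K$ do not both vanish at $t$, so
$\dim\nabla_tU=2k$ by \eqref{eq:perp}. Moreover, $H:=K(t)F-F(t)K\in W$ has a
simple zero at $t$. Let $Q\in(\nabla_tU)^\perp\setminus\{0\}$. For small
$\epsilon\neq0$ the polynomial $\tilde Q:=Q+\epsilon H_t$ does not vanish at $t$,
and $(z-t)\tilde Q\in W$. Hence
\[
S_{n-1}(Q)\leq S_{n-1}(\tilde Q)=S_n\big((z-t)\tilde Q\big)-1\leq n-1-2k.
\]

For the converse, let $E\subset\overline\R$ be the finite set consisting of
$\infty$ and the exceptional values of $t$. We have to show that the open subset
\[
O:=\{F\in W\setminus\{0\}:\ S_n(F)>n-2k\}
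\]
of $W$ is empty. No $F\in O$ vanishes at a point $t\in\R\setminus E$, since
otherwise $S_{n-1}(F_t)\geq S_n(F)-1>n-1-2k$, although
$F_t\in(\nabla_tU)^\perp$.

Call $F\in W\setminus\{0\}$ generic if its order at each point of $E$ is the
smallest that occurs in $W$. The remaining elements of $W$ form a finite union
of proper subspaces. If $O\neq\emptyset$, then $O$ contains a generic $F$. All
zeros of $F$ in $\overline\R$ lie in $E$, and so every generic element of $W$
belongs to $O$. Now let $K\in W$ be independent of $F$. Then $F-cK$ is generic
for all but finitely many $c\in\R$. Since $F/K$ takes infinitely many values on
$\R\setminus E$, some generic $F-cK$ vanishes at a point of $\R\setminus E$.
This is a contradiction.
\end{proof}

\section{Extensions of the Theorems of Rolle and Laguerre}\label{sec:rolle}

For a space $U$ of polynomials we write $U':=\{u':u\in U\}$. For $m=0$ the
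following theorem reduces to the fact that differentiation preserves the reality
of all zeros.

\begin{theorem}[Extension of Rolle's theorem]\label{thm:rolle}
Let $m\in\N_0$ and $n\geq2m+2$. Let $U\subset X\subset\R_n[z]$ be unisolvent
spaces of dimensions $2m$ and $2m+2$. Suppose that every non-zero element of $X$
has degree $\geq n-2m-1$ and that $U'$ is a Grace space in $\R_{n-1}[z]$. Then
$X'$ is a unisolvent space of dimension $2m+2$.
\end{theorem}

The proof attaches to $\psi\in X\setminus U$ a map $\Phi:\U\to\C$, which equals
$\psi$ when $m=0$. In general $\Phi$ is not holomorphic, but it behaves
topologically like a real polynomial without zeros in $\U$. This is enough to
exclude critical points. The local analysis in Step 1 is of the kind used for
Lewy's theorem on harmonic mappings \cite{lewy}.

\begin{proof}
Since $n-2m-1\geq1$, differentiation is injective on $X$. Hence $\dim X'=2m+2$
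and $\dim U'=2m$. By Lemma \ref{lem:basic}(b), $U'$ is unisolvent. Therefore,
for every $w\in\U$, the real linear map
\begin{equation}\label{eq:jet}
U\to\C^m,\qquad u\mapsto\big(u'(w),\ldots,u^{(m)}(w)\big),
\end{equation}
is bijective.

Suppose that there is a $\psi\in X\setminus\{0\}$ such that $\psi'$ has a zero of
order $\geq m+1$ at a point $w_0\in\U$. Then $\psi\notin U$, because
\eqref{eq:jet} is injective. For $w\in\U$ let $r_w$ be the unique polynomial in
$\psi+U$ with
\begin{equation}\label{eq:r}
r_w'(w)=\cdots=r_w^{(m)}(w)=0,
\end{equation}
and set
\[
\Phi(w):=r_w(w),\qquad a(w):=r_w^{(m+1)}(w).
\]
Both functions are real analytic in $\U$. We have $r_{w_0}=\psi$, and $X$ is
unisolvent. Hence
\begin{equation}\label{eq:contra}
a(w_0)=0\qquad\mbox{and}\qquad\Phi(w)\neq0\quad\mbox{for all }w\in\U.
\end{equation}
We will show in four steps that this is impossible.

\smallskip
\emph{Step 1: local behavior.} We claim that the differential of $\Phi$ has the
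form
\begin{equation}\label{eq:dPhi}
d\Phi_w(\xi)=M_w\big(a(w)\xi\big),\qquad\xi\in\C,
\end{equation}
where $M_w:\C\to\C$ is real linear, invertible, and real analytic in $w$.

For $m=0$ we take the identity. For $m\geq1$ and $\eta\in\C$ let $u\in U$ be the
preimage of $(0,\ldots,0,\eta)$ under \eqref{eq:jet}, and set $M_w\eta:=-u(w)$.
If $M_w\eta=0$, then $u$ vanishes to order $\geq m$ at $w$. Since $U$ is
unisolvent, this gives $u=0$ and $\eta=0$. So $M_w$ is invertible. Now let
$\dot r\in U$ be the derivative of $w\mapsto r_w$ in the direction $\xi$.
Differentiating \eqref{eq:r} gives
\[
\dot r^{(j)}(w)=0\quad(1\leq j<m),\qquad\dot r^{(m)}(w)=-a(w)\xi.
\]
Since $r_w'(w)=0$, we obtain $d\Phi_w(\xi)=\dot r(w)=M_w(a(w)\xi)$, as claimed.

Step 3, which does not use this step, shows that $\Phi$ is not constant. So for
fixed $w\in\U$ we can write
\[
\Phi(w+\xi)=\Phi(w)+Q(\xi)+O(|\xi|^{p+1}),
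\]
where $Q\neq0$ is a homogeneous polynomial in $\xi$ and $\bar\xi$ of some degree
$p\geq1$. By \eqref{eq:dPhi}, the map $M_w^{-1}\circ dQ_\xi$ differs from
multiplication by $a(w+\xi)$ only by $O(|\xi|^p)$. As it is homogeneous of degree
$p-1$ in $\xi$, it must be complex linear. Thus $M_w^{-1}Q$ is holomorphic, and
there is a $c\neq0$ with
\begin{equation}\label{eq:local}
\begin{aligned}
\Phi(w+\xi)&=\Phi(w)+M_w(c\xi^p)+O(|\xi|^{p+1}),\\
a(w+\xi)&=pc\xi^{p-1}+O(|\xi|^p).
\end{aligned}
\end{equation}
Consequently, the image of every small circle around $w$ winds $\pm p$ times
around $\Phi(w)$, and $\Phi$ is an open map. The critical points of $\Phi$ are
the zeros of $a$. They are isolated, and at each of them $p\geq2$.

\smallskip
\emph{Step 2: for $y\in\R$ we have $\Im\Phi(w)\to0$ as $w\to y$.} This is clear
for $m=0$, so let $m\geq1$. Set $Y:=\{u'(y+z):u\in U\}$. By Lemma
\ref{lem:basic}, the space $Y$, its dilates $Y_\rho$, and their limit $Y_0$ are
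Grace spaces. In particular, $Y_0$ is unisolvent.

For $|\omega|=1$ let $I_\omega$ be the space of multiples of
$(z-\omega)^m(z-\bar\omega)^m$ in $\R_{n-1}[z]$. It has codimension $2m$ and
depends continuously on $\omega$. We have $Y_0\cap I_\omega=\{0\}$, by
unisolvence if $\omega\notin\R$ and by Lemma \ref{lem:dil} if $\omega=\pm1$. By
compactness, the projections of $\R_{n-1}[z]$ onto $I_\omega$ along $Y_\rho$
exist and are uniformly bounded for $|\omega|=1$ and small $\rho$.

Write $w=y+\rho\omega$. By \eqref{eq:r}, the corresponding projection maps
$\psi'(y+\rho z)$ to $r_w'(y+\rho z)$. Hence there is a constant $C$ such that,
for all $w\in\U$ close to $y$, we have $|r_w'|\leq C$ on the disk of radius
$|w-y|$ around $y$. Since $r_w(y)$ is real,
\[
|\Im\Phi(w)|\leq|r_w(w)-r_w(y)|\leq C|w-y|.
\]

\smallskip
\emph{Step 3: $\Phi(w)\to\infty$ as $w\to\infty$ in $\U$.} Suppose that $\Phi$
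stays bounded along a sequence $w_\nu=\rho_\nu\omega_\nu$ with
$1\leq\rho_\nu\to\infty$ and $|\omega_\nu|=1$. Let $N_\nu$ be the largest modulus
of a coefficient of $r_{w_\nu}(\rho_\nu z)$.

An element of $X$ is determined by its coefficients of
$z^{n-2m-1},\ldots,z^n$, and the affine space $\psi+U$ does not contain $0$. So
there is a $\delta>0$ such that, for every $w$, one of these coefficients of
$r_w$ has modulus $\geq\delta$. It follows that
$N_\nu\geq\delta\rho_\nu\to\infty$.

Passing to a subsequence, we can assume that $\omega_\nu\to\omega$ and
\[
r_{w_\nu}(\rho_\nu z)/N_\nu\to s(z)\in(U+\R\psi)_\infty\setminus\{0\}.
\]
Then $s(\omega)=\lim\Phi(w_\nu)/N_\nu=0$, and by \eqref{eq:r} the derivative $s'$
is divisible by $(z-\omega)^m(z-\bar\omega)^m$. If $\omega$ is real, it is
therefore a zero of $s$ of order $\geq2m+1=\dim(U+\R\psi)$. This contradicts
Lemma \ref{lem:dil}. If $\omega$ is not real, then $s$ has at least $2m+2$ zeros
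in $\C\setminus\{0\}$. This is impossible as well, since $\deg s\leq n$ and, by
Lemma \ref{lem:dil}, $s$ is divisible by $z^{n-2m-1}$.

\smallskip
\emph{Step 4: the contradiction.} By Step 1, $\Phi$ has at most countably many
critical values. We can therefore choose an open ray
\[
\Lambda=\{\Phi(w_0)+\tau\eta:\ \tau>0\},\qquad\Im\eta\neq0,
\]
which contains no real number and no critical value. By \eqref{eq:contra}, its
closure $\overline\Lambda$ in $\C$ does not contain $0$.

By Steps 2 and 3, compact subsets of $\Lambda$ have compact preimages in $\U$.
Hence $\Phi:\Phi^{-1}(\Lambda)\to\Lambda$ is a proper local homeomorphism, and
thus a covering. So $\Phi^{-1}(\Lambda)$ is a disjoint union of arcs
$\gamma:(0,\infty)\to\U$ with $\Phi(\gamma(\tau))=\Phi(w_0)+\tau\eta$. As
$\tau\to\infty$ we have $|\Im\Phi(\gamma(\tau))|\to\infty$. By Step 2,
$\gamma(\tau)$ then has no limit point in $\U\cup\R$, and so
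$\gamma(\tau)\to\infty$.

Let $B\subset\U$ be a small closed disk around $w_0$. By \eqref{eq:local} we have
$\Phi\neq\Phi(w_0)$ on $B\setminus\{w_0\}$, and $\Phi(\partial B)$ winds $\pm p$
times around $\Phi(w_0)$. Here $p\geq2$ because $a(w_0)=0$. For small $\tau$ the
regular value $\Phi(w_0)+\tau\eta$ therefore has at least two preimages in $B$.
They lie on two different arcs $\gamma_1$ and $\gamma_2$. For smaller parameters
these arcs cannot meet $\partial B$, so both tend to $w_0$ as $\tau\to0$.

It follows that $\Gamma:=\gamma_1\cup\gamma_2\cup\{w_0,\infty\}$ is a Jordan
curve on the Riemann sphere. The connected set $\C\setminus\U$ lies in one
component of the complement of $\Gamma$. Let $\Omega$ be the other component.
Then $\Omega\cup\Gamma$ is a compact subset of $\U\cup\{\infty\}$. With
$\Phi(\infty):=\infty$, the map $\Phi$ is continuous on it by Step 3, and
$\Phi(\Gamma)=\overline\Lambda\cup\{\infty\}$. Hence
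$\Phi(\Omega)\setminus\overline\Lambda$ is relatively closed in the connected set
$\C\setminus\overline\Lambda$. Since $\Phi$ is an open map, it is also open and
non-empty. So it is all of $\C\setminus\overline\Lambda$, and $\Phi$ vanishes
somewhere in $\Omega$. This contradicts \eqref{eq:contra}.
\end{proof}

\begin{theorem}[Extension of Laguerre's theorem on polar derivatives]
\label{thm:polar}
Let $m\in\N_0$ and $n\geq2m+2$. Suppose $U\subset X\subset\R_n[z]$, where $U$ is
a Grace space of dimension $2m$ and $X$ is a unisolvent space of dimension
$2m+2$. Then, for all but finitely many $t\in\R$, $\nabla_tU$ is a Grace space of
dimension $2m$ and $\nabla_tX$ is a unisolvent space of dimension $2m+2$ in
$\R_{n-1}[z]$.
\end{theorem}

\begin{proof}
The assertion on $\nabla_tU$ is contained in Lemma \ref{lem:remove}. Let $t\neq0$
be such that it holds and such that the Wronskian of a basis of $X$ does not
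vanish at $-1/t$. This excludes only finitely many $t$. Every non-zero element of
$X$ then has order $\leq2m+1$ at $-1/t$.

Set $A:=\big(\begin{smallmatrix}1&0\\-t&1\end{smallmatrix}\big)$, so that
$A_n[u](z)=(1-tz)^nu(z/(1-tz))$. The order of $A_n[u]$ at $\infty$ equals that of
$u$ at $-1/t$. Hence all non-zero elements of $A_n[X]$ have degree
$\geq n-2m-1$. A direct calculation gives
\[
(A_n[u])'=nA_{n-1}[\nabla_tu].
\]
By Lemma \ref{lem:basic}(b), the spaces $A_n[U]\subset A_n[X]$ therefore satisfy
the assumptions of Theorem \ref{thm:rolle}. Thus $A_{n-1}[\nabla_tX]$ is
unisolvent of dimension $2m+2$, and so is $\nabla_tX$.
\end{proof}

\section{Linear Operators That Do Not Increase the Number of Non-Real Zeros}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:grace}]
Grace spaces are unisolvent by Lemma \ref{lem:basic}(b). Since $\{0\}$ is a Grace
space, the converse follows by repeated application of the following claim.

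\textbf{Claim:} \textit{Let $U\subset X\subset\R_n[z]$ have dimensions $2m$ and
$2m+2$. If $U$ is a Grace space and $X$ is unisolvent, then $X$ is a Grace
space.}

We fix $m$ and use induction on $n\geq2m+1$. If $n=2m+1$, then $X^\perp=\{0\}$
and there is nothing to prove.

If $n=2m+2$, then $X^\perp$ is spanned by one polynomial $F$. For $w\in\U$ the
polynomial $u_w:=(z-w)^{m+1}(z-\bar w)^{m+1}$ does not belong to $X$. So the real
number $\langle F,u_w\rangle_n$ is never $0$, and it has the same sign for all
$w\in\U$. If $t\in\R\setminus\{0\}$ and $w\to-1/t$, then it tends to
$t^{-n}F(t)$ by \eqref{eq:repr}. Since $n$ is even, $F$ does not change sign on
$\R$. Hence $S_n(F)=0$, as required.

If $n\geq2m+3$, then Theorem \ref{thm:polar} and the induction hypothesis show
that $\nabla_tX$ is a Grace space of dimension $2m+2$ for all but finitely many
$t$. By Lemma \ref{lem:remove}, $X$ is a Grace space.
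\end{proof}

For $z_1,\ldots,z_k\in\U$ we write $P_k(z):=\prod_{i=1}^k(z-z_i)(z-\bar z_i)$.

\begin{lemma}\label{lem:det}
If $2k>n+1$, then $D_k\equiv0$. If $2k\leq n+1$, then $D_k(z_1,\ldots,z_k;w)=0$
if, and only if, $P_k$ divides $T[F]$ for some $F\in V_k(w)\setminus\{0\}$.
\end{lemma}

\begin{proof}
Dividing the determinant in \eqref{eq:D} by $\prod_{i<l}(\zeta_l-\zeta_i)$
amounts to replacing the values at $\zeta_i$ by the divided differences at
$\zeta_1,\ldots,\zeta_i$. These $2k$ divided differences of a polynomial all
vanish exactly when it is divisible by $P_k$. Hence $D_k=0$ if, and only if,
$P_k$ divides $T[F]$ for a combination $F$, with complex coefficients not all
$0$, of the $2k$ polynomials $\partial_w^j(1+zw)^n$, $j<k$, and their conjugates.

If $2k>n+1$, some such combination is the zero polynomial. Otherwise the
assertion follows from Lemma \ref{lem:sh}(a) by taking real and imaginary parts,
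since $T$ and $P_k$ are real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose (a) holds, and choose $H\in\R_n[z]$ with $Z(T[H])=2\kappa(T)$. If
$2e>n$, then $Z(H)\leq n<2d$, and (a) gives $2\kappa(T)\leq n<2e$. This is
absurd, so $2e\leq n$.

Now let $k\leq e$ and $F\in V_k(w)\setminus\{0\}$. By Lemma \ref{lem:sh}(b) and
(a) we have $Z(T[F])\leq2k-2$. To see that $T[F]\neq0$ we use a perturbation, as
is done in \cite{bb} for $k=1$. For small $\epsilon\neq0$ we still have
$S_n(F+\epsilon H)\geq n-2k+2$, and so $Z(F+\epsilon H)\leq2k-2$. If $T[F]=0$,
then (a) would give $2\kappa(T)=Z(\epsilon T[H])\leq2k-2$, contrary to
$k\leq e$. Thus (a) implies (c).

By Lemma \ref{lem:det}, (c) implies (b).

Finally, suppose that (b) holds and (a) does not. Then there are $k\in\N$ and
$F\in\R_n[z]$ with $Z(F)=2k-2<2d$ and $Z(T[F])\geq2k$. In particular $k\leq e$,
and so $2k\leq n+1$ by Lemma \ref{lem:det}. We move the zeros of $F$ in
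$\overline\R$ slightly so that they become real and simple. This does not change
$Z(F)$ and does not decrease $Z(T[F])$. We can therefore assume that
\begin{equation}\label{eq:many}
S_n(F)=n-2k+2.
\end{equation}
Choose $z_1,\ldots,z_k\in\U$ such that $P_k$ divides $T[F]$, and set
\[
W_j:=\{K\in\R_n[z]:\ P_j\mbox{ divides }T[K]\},\qquad j=1,\ldots,k.
\]
The codimension of $W_j$ is at most $2j$. By (b) and Lemma \ref{lem:det} we have
$W_j\cap V_j(w)=\{0\}$ for all $w\in\U$. Hence the codimension is exactly $2j$,
and $U_j:=W_j^\perp$ is unisolvent by Lemma \ref{lem:basic}(a). Since
$U_1\subset\cdots\subset U_k$, Theorem \ref{thm:grace} shows that $U_k$ is a
Grace space. But $F\in W_k=U_k^\perp$, so $S_n(F)\leq n-2k$. This contradicts
\eqref{eq:many}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
The space $\R_n[z]$ is the direct sum of the spaces
\[
E_l:=\big\{\Re[c(1+iz)^{n-l}(1-iz)^l]:\ c\in\C\big\},\qquad0\leq l\leq n/2,
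\]
and $\dim E_l=2$ for $l<n/2$. For $1\leq j\leq n/2$ we have
\[
V_j(i)=\bigoplus_{l<j}E_l\qquad\mbox{and}\qquad
L_j:=\bigoplus_{l\geq j}E_l=(1+z^2)^j\,\R_{n-2j}[z].
\]
Let $B_\epsilon$ act on $E_l$ as multiplication by $\epsilon^{-l}$. Let $R$ be an
invertible operator which interchanges $E_{k-1}$ and $E_k$ and is the identity on
all other $E_l$. We show that $T:=(RB_\epsilon)^{-1}$ has the required properties
for small $\epsilon>0$.

Let $P\in\R_{2j}[z]\setminus\{0\}$ be non-negative on $\R$. The non-zero elements
of $P\,\R_{n-2j}[z]$ satisfy $S_n\leq n-2j$. By Lemma \ref{lem:sh}(b) this space
is therefore complementary to $V_j(i)$, and so it is the graph of a linear map
$L_j\to V_j(i)$. Up to scalar multiples the admissible $P$ form a compact set, so
these maps are uniformly bounded. It follows that
\[
T^{-1}\big[P\,\R_{n-2j}[z]\big]\to R[L_j]\qquad(\epsilon\to0),
\]
uniformly in $P$.

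If $j\neq k$, then $R[L_j]=L_j$, and all non-zero elements of $L_j$ satisfy
$Z\geq2j$. By compactness the same holds for all subspaces close to $L_j$. By
Lemma \ref{lem:sh}(b) these meet each $V_j(w)$ only in $0$. So $D_j$ has no zero
in $\U^{j+1}$ by Lemma \ref{lem:det}.

On the other hand, $R[L_k]$ contains $E_{k-1}\subset V_k(i)$. For small
$\epsilon$ there is thus an $F$ with $S_n(F)\geq n-2k+2$ such that $T[F]$ is a
non-zero multiple of $(1+z^2)^k$. Then $Z(T[F])>Z(F)$.
\end{proof}

\section{Injective Operators and Complex Zero Decreasing Sequences}
\label{sec:seq}

We use the following theorem of P\'olya \cite{polya}. \emph{If $f_1,\ldots,f_N$
are real analytic on $\R$ and none of the Wronskians $W(f_1,\ldots,f_j)$,
$j\leq N$, has a real zero, then every non-trivial real combination of
$f_1,\ldots,f_N$ has at most $N-1$ real zeros, counted with multiplicity.} It
follows by induction from Rolle's theorem, since the functions $(f_i/f_1)'$,
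$2\leq i\leq j$, have the Wronskian $W(f_1,\ldots,f_j)/f_1^j$.

\begin{proof}[Proof of Theorem \ref{thm:inj}]
Condition \eqref{eq:test} is clearly necessary. Suppose it holds, and let
$F\in\R_n[z]$ satisfy $c:=Z(T[F])>0$. Let $P$ be the real factor of $T[F]$ of
degree $c$ that has no real zeros, and set
\[
Y:=\{K\in\R_n[z]:\ P\mbox{ divides }T[K]\}.
\]
By \eqref{eq:test} and the injectivity of $T$, the space $Y$ contains no non-zero
polynomial $(z-y)^rg$ with $y\in\R$ and $\deg g<c$. In particular,
$Y\cap\R_{c-1}[z]=\{0\}$. Since $F\in Y$, we have $\deg F=c+N-1$ for some
$N\geq1$.

The codimension of $Y$ is at most $c$. Hence $Y^{(j)}:=Y\cap\R_{c+j-1}[z]$ has
dimension exactly $j$ for $1\leq j\leq N$. Choose $f_1,\ldots,f_N$ such that
$f_1,\ldots,f_j$ span $Y^{(j)}$. No non-zero element of $Y^{(j)}$ has a real zero
of order $\geq j$, because the remaining factor would have degree $<c$. This
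means that $W(f_1,\ldots,f_j)$ has no real zero. By P\'olya's theorem, $F$ has at
most $N-1$ real zeros, and thus $Z(F)\geq c$.
\end{proof}

To see that injectivity is needed, define $T$ on $\R_3[z]$ by
\[
F=a(z^3-3z)+b(3z^2-1)+cz+d\ \longmapsto\ a(1+z^2)+cz+d(1-z^2).
\]
If $Z(T[F])>0$, then $c^2+4d^2<4a^2$. At $z=\pm1/\sqrt3$ the Cauchy--Schwarz
inequality then gives
$(cz+d)^2<\frac73a^2<\frac{64}{27}a^2=a^2(z^3-3z)^2$. So $F$ has three simple
real zeros. It follows that \eqref{eq:test} holds, although $T[z^3-3z]=1+z^2$.

In the remaining proofs we use that $F\mapsto F'-cF$ is complex zero decreasing
for every $c\in\R$ (the Hermite--Poulain theorem, see \cite{cc04}). In
particular, $\Delta_n$ is complex zero decreasing on $\R_n[z]$. So is
$\Delta_n^*$, which by \eqref{eq:shift} turns into $\Delta_n$ when the order of
the coefficients is reversed.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
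For $0\leq j\leq l$ the polynomial $\theta^j(1+z)^l$ has order exactly $l-j$ at
$-1$. Hence
\begin{equation}\label{eq:span}
\{P(\theta)(1+z)^l:\ P\in\R_d[z]\}=(1+z)^{l-d}\,\R_d[z],\qquad0\leq d\leq l.
\end{equation}
Since $P(\theta)H=\big(P(\theta)(1+z)^n\big)*_nH$, the condition on $H$ is
necessary.

Suppose now that it holds and that $H\neq0$. Write $H=z^sK$ with $K(0)\neq0$ and
$N:=\deg K$. Since $P(\theta)H=z^sP(\theta+s)K$, the polynomial $K$ satisfies the
same condition. In particular, its zeros $x_1,\ldots,x_N$ are real. If $N\geq1$,
then $\theta K-cK$ is, for every $c\in\R$, a non-zero polynomial with only real
zeros. So the imaginary part of
\[
\frac{\theta K}K=N+\sum_{j=1}^N\frac{x_j}{z-x_j}
\]
has constant sign in $\U$. Just above $x_j$ this is the sign of $-x_j$. Hence all
$x_j$ have the same sign, and none of the $N+1$ coefficients of $K$ vanishes.
The operator $L[F]:=F*_NK$ on $\R_N[z]$ is therefore injective.

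We verify \eqref{eq:test} for $L$. For $y=0$ it holds because $L$ is diagonal.
Since $L$ commutes with the substitutions $z\mapsto cz$, it remains to consider
$y=-1$. Let $l:=r+\deg g\leq N$. By \eqref{eq:span} we have
$(1+z)^rg=P(\theta)(1+z)^l$ with $\deg P\leq\deg g$. Moreover,
$(1+z)^l=\Delta_{l+1}^*\cdots\Delta_N^*(1+z)^N$. All operators involved are
diagonal, so
\[
L[(1+z)^rg]=\Delta_{l+1}^*\cdots\Delta_N^*\,P(\theta)K.
\]
This polynomial has at most $Z(P(\theta)K)\leq\deg g$ non-real zeros. By Theorem
\ref{thm:inj}, $L$ is complex zero decreasing.

Finally, \eqref{eq:shift} shows that, for $F\in\R_n[z]$,
\[
F*_nH=z^s\,L\big[\Delta_{N+1}\cdots\Delta_{N+s}\,
\Delta_{N+s+1}^*\cdots\Delta_n^*F\big].
\]
The right-hand side is obtained from $F$ by complex zero decreasing operations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:karlin}]
On $\R_n[z]$ the operator $z^j\mapsto\lambda_jz^j$ is $F\mapsto F*_nJ_n$. So (a)
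and (b) are equivalent by Theorem \ref{thm:finite}.

Suppose (a) and (b) hold. Then $\{\lambda_j\}$ is a multiplier sequence. By the
theorem of P\'olya and Schur \cite{ps}, $\Psi(z)$ or $\Psi(-z)$ has the form
$Cz^se^{\alpha z}\prod_j(1+\alpha_jz)$ with $\alpha,\alpha_j\geq0$ and
$\sum\alpha_j<\infty$. Thus $\Psi$ is entire of exponential type. The polynomials
$(P(\theta)J_n)(z/n)$ converge locally uniformly to $P(\theta)\Psi$, and (c)
follows from Hurwitz's theorem.

For the converse, define
\[
\mathcal J_n\Big[\sum_j\frac{\gamma_j}{j!}z^j\Big]
:=\sum_{j=0}^n\binom nj\gamma_jz^j.
\]
This operator is complex zero decreasing on $\R[z]$. Indeed, $\mathcal J_n[f]$
arises from $f(d/dz)z^n$ by reversing the coefficients. For $f\neq0$ write
$f=f_1f_2$ with real factors such that $Z(f_1)=0$ and $\deg f_2=Z(f)$. Then
$f_2(d/dz)z^n$ has at most $\deg f_2$ zeros different from $0$. By the
Hermite--Poulain theorem, applying $f_1(d/dz)$ does not increase $Z$.

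Now suppose (c) holds, and set $f:=P(\theta)\Psi$. This is a real entire function
of exponential type with $Z(f)\leq\deg P$. By Hadamard's factorization theorem it
is a locally uniform limit of real polynomials $f_\nu$ with $Z(f_\nu)\leq\deg P$.
The polynomials $\mathcal J_n[f_\nu]$ have at most $\deg P$ non-real zeros and
converge to $\mathcal J_n[f]=P(\theta)J_n$. This proves (b).
\end{proof}

\end{document}
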